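# Local models for random clusters and loops, and unambiguous certificates of connectivity in the plane

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask when a lattice model that gives a weight to each connected component is the projection of a model with finitely many states, local constraints and positive local weights. For the random-cluster model such representations were known for integer $q$ and, in the plane, for $q\ge 4$ and $q=4\cos^2(\pi/k)$. We determine all the cases: a representation exists on $\mathbb Z^d$, $d\geq 2$, if and only if $d=2$ or $q$ is an integer.

The necessary condition comes from a bound on the rank of a matrix of probabilities. The sufficient condition is the main part of the paper. We build local rules that mark exactly one place in each finite cluster of a planar colouring, and that can be satisfied in only one way. The same rules represent the loop $O(n)$ model for every $n>0$, give the planar even and odd shifts finite type covers of equal entropy, and recognize connected pictures unambiguously.

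## 1. Introduction

### 1.1. Random clusters and loops: origins and context

The random-cluster model was introduced by Fortuin and Kasteleyn [7] to treat percolation and the Ising and Potts models together; see [10]. Each edge of a graph is open or closed. A configuration receives a factor $p$ for each open edge, $1-p$ for each closed edge, and $q$ for each cluster. Similarly, the loop $O(n)$ model gives a family of disjoint loops a factor $x$ for each edge and $n$ for each loop. These definitions make sense for all real $q,n>0$, but they are not local. For some parameters, locality can be restored with hidden variables.

**Example 1.** Let $q$ be an integer. Give each vertex one of $q$ colours, and require equal colours at the two ends of every open edge. Summing over the colours produces the factor $q$ for each cluster. This is the coupling of Edwards and Sokal [6].

**Example 2.** In the plane, orient every loop, and give a turn through the angle $\theta$ the weight $t^{\theta/2\pi}$. Summing over the two orientations produces the factor $n=t+t^{-1}$ (Baxter, Kelland and Wu [2]). Applied to the boundaries of clusters, this represents the random-cluster model with $q=n^2$. The weights are positive for $n\ge2$. For $n<2$ they are complex, and the local model is no longer a probability measure.

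Pasquier's height models [16] have positive weights for $n=2\cos(\pi/k)$; see [17, Section 3.4.2] for an account of these local representations. Together, these constructions miss all but countably many values of $q\in(0,4)$ and $n\in(0,2)$. This is the range of the continuous planar phase transitions. We know of no representation for the missing values that is both local and positive, and of no proof that none exists. We have not seen the question stated as a formal conjecture. We settle it in every dimension.

### 1.2. Connectivity and shifts of finite type

A related question has been studied for tilings. Reinhardt [19] proved that connectivity of a planar picture can be *certified* by local rules, and Kari and Moore [12] did the same for acyclicity of planar directed graphs.

Call an *island* a connected component of $1$s in a binary configuration. The *even shift* and the *odd shift* consist of the configurations whose finite islands all have even, respectively odd, size. The even shift is sofic in every dimension. Cassaigne announced that the odd shift is sofic in the plane, and Gladkov and Mitrofanov proved that it is not sofic for $d\ge3$; see [9].

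Such certificates involve choices, for instance the choice of a spanning tree. This is harmless when only their existence matters, but it distorts any count. The number of certificates depends on the configuration, so it changes the probabilities and can add entropy. The second effect is the subject of Weiss's question [3, 5]: does a sofic shift have a cover of finite type with the same entropy? What we need is a certificate of connectivity that is *unique*.

### 1.3. Main results

The terms used here are defined in Section 1.4.

**Theorem 1.** *Let $d\ge2$, $0<p<1$ and $q>0$, and let $\mu$ be a random-cluster measure on $\mathbb Z^d$ with these parameters. The following are equivalent:*

1. *$\mu$ has a local representation;*
2. *$\mu$ is a projection of a Markov field on a finite alphabet;*
3. *$d=2$ or $q$ is an integer.*

*For $d=2$, one shift of finite type and one projection without diamonds serve for all $p$, $q$ and $\mu$. If $\mu$ is translation invariant, the representing measure can be chosen translation invariant.*

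**Theorem 2.** *For all $n,x>0$, every limit measure of the loop $O(n)$ model on the hexagonal lattice has a local representation.*

For $M\geq 1$ and a nonempty set $R\subseteq\mathbb Z/M\mathbb Z$, let $Y_{M,R}$ be the shift of binary configurations in which the size of every finite island belongs to $R$ modulo $M$.

**Theorem 3.** *(a) On $\mathbb Z^2$, every $Y_{M,R}$ is the image of a shift of finite type under a projection without diamonds. In particular, the even and odd shifts have covers of finite type of equal entropy.*

*(b) On $\mathbb Z^d$ with $d\ge3$, the even shift has no cover of finite type of equal entropy.*

**Section 2** proves the negative statements. It combines the usual cut argument for sofic shifts with a classical fact about the symmetric group. **Section 3** proves the positive statements, and does not depend on Section 2.

### 1.4. Basic definitions

**Shifts.** Alphabets are finite, and distances are measured in the maximum norm. A *shift of finite type* (SFT) $X\subseteq A^{\mathbb Z^d}$ of range $r$ is defined by forbidden patterns of diameter at most $r$. A pattern is *locally admissible* if it contains none of them. The *border* of a box consists of its sites within distance $r$ of its complement. A pattern on a box can be replaced by any locally admissible pattern with the same border without creating a forbidden pattern.

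A *projection* $\pi$ is a map between alphabets, applied at every site. A *cover of finite type* of a shift $Y$ is an SFT that projects onto $Y$. General sliding block codes reduce to projections by recoding. A *diamond* is a pair of distinct configurations of $X$ that have the same projection and differ at finitely many sites.

If there are no diamonds, a pattern of $X$ on a box is determined by its border and its projection. Hence $X$ and $\pi(X)$ have the same topological entropy.

**Measures.** A probability measure on $A^{\mathbb Z^d}$ is a *Markov field* if, for some $r$ and every finite set $\Delta$, the conditional law on $\Delta$ given the rest depends only on the letters within distance $r$ of $\Delta$.

Let $X$ be an SFT and let $w:A\to(0,\infty)$. Write $w(P)$ for the product of the weights of the letters of a pattern $P$. A probability measure $\nu$ on $X$ is *Gibbs* for $w$ if

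$$\nu[P]\,w(P')=\nu[P']\,w(P) \tag{1}$$

whenever $P,P'$ are locally admissible patterns on a box and have the same border. Equivalently, given the letters outside a finite set, the admissible fillings have probabilities proportional to their weights. Such a measure is a Markov field.

**Definition 1.** A *local representation* of a measure $\mu$ consists of an SFT, positive weights on its letters, a Gibbs measure $\nu$ for these weights, and a projection that maps $\nu$ to $\mu$.

After recoding, the SFT may be taken to have nearest-neighbour rules.

**The models.** We encode an edge configuration by writing at each site $z$ the states of the $d$ edges $\{z,z+e_i\}$. Put $\lambda=p/(1-p)$. For a box $\Lambda$ and an edge configuration $\xi$, the measure $\phi_\Lambda^\xi$ is carried by the configurations equal to $\xi$ on the edges not contained in $\Lambda$. It is proportional to

$$\lambda^{\#\{\text{open edges in }\Lambda\}}\;q^{\#\{\text{clusters meeting }\Lambda\}}.$$

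We call $\mu$ a *random-cluster measure* if, for every box $\Lambda$, its marginal on the edges of $\Lambda$ is a convex combination of the finitely many marginals of the $\phi^\xi_\Lambda$. This includes all DLR measures and all limit measures in the sense of [10], in particular the free and wired ones.

For the loop model, colour the sites of the triangular lattice black or white, with all sites outside a finite simply connected domain white. The interfaces between the colours are disjoint loops on the hexagonal lattice. Give a colouring the weight $x^{\text{total length}}\,n^{\text{number of loops}}$. A *limit measure* is a weak limit of the resulting laws of loops along domains increasing to the whole lattice.

## 2. A necessary condition for a measure to have a local representation

### 2.1. The rank across a cut

In a Markov field, two halves of a box interact only through a thin layer of letters. For probabilities, this gives a bound on a rank, as for the connection matrices of [8].

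Let $Q=[-5m,5m]^d$. Let $Q_-$ be the set of its sites with negative first coordinate, and let $Q_+=Q\setminus Q_-$.

**Proposition 1.** *Let $\mu$ be a projection of a Markov field. Then the matrix $\big(\mu[P_-\cup P_+]\big)$, indexed by the patterns $P_-$ on $Q_-$ and $P_+$ on $Q_+$, has rank $2^{O(m^{d-1})}$.*

*Proof.* Let $\nu$ be the Markov field and $r$ its range. Let $B$ be the set of sites outside $Q_-$ and within distance $r$ of it. Condition the hidden configuration $y$ on the complement of $Q_-$. This gives

$$\mu[P_-\cup P_+]=\sum_{b}\nu\big(\pi y|_{Q_-}=P_-\;\big|\;y|_B=b\big)\;\nu\big(y|_B=b,\ \pi y|_{Q_+}=P_+\big),$$

where $b$ runs over the patterns on $B$ of positive probability. Each term is a matrix of rank at most one, and $|B|=O(m^{d-1})$. ∎

Write $\operatorname{cyc}(\sigma)$ for the number of cycles of a permutation $\sigma$.

**Lemma 1.** *If $q$ is not an integer, the matrix $K_q=\big(q^{\operatorname{cyc}(\sigma^{-1}\tau)}\big)_{\sigma,\tau\in S_m}$ is invertible.*

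*Proof.* This is the matrix of multiplication by $\sum_\sigma q^{\operatorname{cyc}(\sigma)}\sigma$ in the group algebra. Jucys [11] showed that this element equals $\prod_{k=1}^m(q+J_k)$, where $J_k=\sum_{i<k}(i\,k)$, and that all eigenvalues of each $J_k$ are integers. So every factor is invertible. ∎

### 2.2. Non-integer cluster weights are not local in dimension at least three

As in [9], we encode permutations by wires. A simple crossbar is enough. For $\sigma,\tau\in S_m$, consider the subset of $\mathbb Z^3$ made of:

- the $2m$ *rows* $[-2m,2m+1]\times\{2j\}\times\{0\}$, for $1\le j\le2m$;
- the $m$ *left columns* $\{-2i\}\times[1,4m]\times\{2\}$ and the $m$ *right columns* $\{2i\}\times[1,4m]\times\{2\}$, for $1\le i\le m$;
- the single sites at height $1$ that join left column $i$ to rows $i$ and $m+\sigma(i)$, and right column $i$ to rows $i$ and $m+\tau(i)$.

This set has $\operatorname{cyc}(\sigma^{-1}\tau)$ connected components. Each has even size and contains a left column. The numbers of sites and of pairs of adjacent sites do not depend on $\sigma,\tau$.

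For $d\ge3$, place $g=m^{d-2}$ crossbars in $\mathbb Z^d$, translated by the vectors $5(0,0,k_3,\dots,k_d)$ with $0\le k_i<m$. They touch neither each other nor the outer layer of $Q$. Give them arbitrary parameters $\boldsymbol\sigma,\boldsymbol\tau\in S_m^{\,g}$. The part in $Q_-$ depends only on $\boldsymbol\sigma$, and the part in $Q_+$ only on $\boldsymbol\tau$.

*Proof of Theorem 1, (1)⇒(2)⇒(3).* The first implication holds because Gibbs measures are Markov fields.

Let $d\ge3$ and suppose that $q$ is not an integer. Consider the pattern on $Q$ whose open edges are those joining two sites of a crossbar. No open edge reaches the outer layer of $Q$. Hence, in any surrounding configuration, changing the parameters changes the number of clusters only through the crossbars. The number of open edges stays the same. The pattern therefore has probability

$$C\prod_{j=1}^g q^{\operatorname{cyc}(\sigma_j^{-1}\tau_j)},$$

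where $C>0$ does not depend on the parameters. These numbers form the matrix $C\,K_q^{\otimes g}$. By Lemma 1 its rank is $(m!)^g=2^{\Omega(m^{d-1}\log m)}$. By Proposition 1, $\mu$ is not a projection of a Markov field. ∎

### 2.3. The even shift behaves like the weight $q=1/2$

We use two known facts. A measure of maximal entropy of an SFT is Gibbs for the constant weight (the Lanford–Ruelle theorem; see [4]). A measure of maximal entropy of any shift on $\mathbb Z^d$ gives equal probabilities to two patterns that can replace each other in every configuration [15].

*Proof of Theorem 3(b).* Let $Y$ be the even shift and $\mu$ a measure of maximal entropy on it.

*Claim. The zero pattern on $Q$ has positive probability.*

Let $L=10m+5$. In any configuration of $Y$ we can rewrite a cube of side $L$ as follows. Put $1$ on its outer layer and $0$ inside. All the islands affected merge into one. If this island is finite and odd, add to it one site of the second layer. The result belongs to $Y$, and the centre of the cube carries a translate of the zero pattern on $Q$.

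Suppose the claim fails. Then the support $Y'$ of $\mu$ avoids this pattern. Take a pattern of $Y'$ on a large cube made of $N$ cubes of side $L$, and rewrite $\lfloor\varepsilon N\rfloor$ of them. The result determines which cubes were rewritten, and it determines the original pattern on the others. So $Y$ has at least

$$\binom{N}{\lfloor\varepsilon N\rfloor}2^{-\varepsilon NL^d}$$

times as many patterns on the large cube as $Y'$. For $\varepsilon<2^{-L^d}$ this factor grows exponentially in $N$. Thus $h(Y)>h(Y')\ge h(\mu)$, a contradiction. The claim follows.

Now allow one optional extra site on top of each left column, at $(-2i,1,3)$ in the coordinates of its crossbar. Record these choices in $a\in\{0,1\}^{gm}$, and consider the indicator of the resulting set as a pattern on $Q$. If it has an odd island, its probability is zero. Otherwise it is interchangeable with the zero pattern, so its probability is a constant $C>0$.

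If there are $k$ islands, exactly $2^{gm-k}$ choices of $a$ make all of them even. Summing the rows $(\boldsymbol\sigma,a)$ of the matrix of Proposition 1 over $a$ therefore gives $C\,2^{gm}K_{1/2}^{\otimes g}$, which has rank $(m!)^g$. So $\mu$ is not a projection of a Markov field.

Suppose that $Y$ had a cover of finite type of equal entropy. An invariant lift of $\mu$ would have maximal entropy, and so would be a Markov field. This is impossible. ∎

## 3. In the plane, clusters can be counted by local rules

### 3.1. Every colouring has a unique certificate: formal result

Let $\Gamma$ be a $\mathbb Z^2$-periodic triangulation of the plane. We use two examples: the triangular lattice, and the barycentric subdivision of the square lattice. Colour the vertices black and white. A *component* is a connected component of one colour.

A triangle that is not monochromatic has two bichromatic sides. Their common vertex is its *apex*. Join the midpoints of these two sides. The segments so obtained form disjoint simple curves, closed or bi-infinite. We call the closed ones *loops*.

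The regions between the curves correspond to the components. Sending a finite component to the outer boundary of its region is therefore a bijection between finite components and loops. In a finite triangulated disc with white boundary, the same holds for the components other than that of the boundary.

A *decoration* will assign a bounded amount of extra data to each vertex, edge and triangle. Whether a triangle is *marked* will be determined by the data next to it.

**Theorem 4.** *There are periodic local rules for decorations of coloured copies of $\Gamma$ with the following properties.*

*(a) Every colouring has a valid decoration.*

*(b) Two valid decorations of the same colouring that differ in finitely many places are equal.*

*(c) In a valid decoration, every loop crosses exactly one marked triangle. The apex of this triangle belongs to the component whose outer boundary is the loop.*

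*(d) The rules can be adapted along the boundary of any finite triangulated disc in $\Gamma$ so that every colouring with white boundary has exactly one valid decoration. This decoration satisfies (c).*

The proof has three steps.

- *Excluding cycles.* Local rules can check that a system of pointers in the plane has no cycle. If each node has exactly one pointer, the certificate is unique. This is Temperley's correspondence (Section 3.2).
- *Choosing a tree.* We single out one spanning tree of a planar directed graph. It is an extreme element for a height function, in the sense of [14, 18, 20]. Extremality is itself a reachability condition, so certifying it seems to require a second tree, chosen freely. Our main observation is that the second tree can be computed locally from the first (Section 3.3).
- *Marking loops.* We let the tree cross each loop only outwards. Euler's formula then produces one mark on each loop (Section 3.4).

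We treat two cases together. In the *finite case*, a graph has a root vertex and a root face incident to it. In the *infinite case*, it is periodic, has bounded faces, and has no root. Two labellings are *close* if they differ in finitely many places; in the finite case this always holds.

### 3.2. Exit systems

Let $K$ be a connected plane graph with no bridge and no edge joining a vertex to itself.

**Definition 2.** An *exit system* assigns to every non-root vertex and every non-root face an incident edge, called its *exit*, so that every edge is assigned exactly once. The exit of a vertex leads to the other endpoint. The exit of a face leads to the face on the other side.

The next lemma is standard [13]. We include the proof because we also need the infinite case.

**Lemma 2.** *(a) In an exit system, neither the exits of vertices nor the exits of faces form a cycle.*

*(b) Two close exit systems with the same vertex exits are equal.*

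*(c) In the finite case, every choice of exits for the non-root vertices that has no cycle extends to an exit system.*

*Proof.* (a) A cycle of vertex exits is a simple closed curve. In the infinite case, take its bounded side. In the finite case the root vertex is not on the cycle, so the two roots lie on the same side; take the other side.

This open disc contains $V$ vertices, $E$ edges and $F$ faces, with $V-E+F=1$. The edges of the cycle are already assigned to its vertices. So the $V+F$ exits of the vertices and faces inside are distinct edges inside. This gives $V+F\le E$, a contradiction. For faces, apply the same argument to the dual graph.

(b) Let $S$ be the finite set of faces where the systems differ, and let $f\in S$. The exit of $f$ in the first system is not a vertex exit. In the second system it is therefore the exit of the face on its other side, which also belongs to $S$. Thus $S$ is closed under the exits of the first system. By (a), it is empty.

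(c) The chosen edges form a spanning tree. The remaining edges form a spanning tree of the dual graph, which we direct towards the root face. ∎

### 3.3. A spanning tree selected by local rules

In this section $\Gamma$ is either the periodic triangulation or a finite triangulated disc. In a disc, the root face $f_0$ is the outer face and the root vertex $v_0$ lies on the boundary.

Fix a set $D$ of *allowed* pairs $(v,e)$, where $v$ is an endpoint of the edge $e$. Such a pair permits $v$ to exit along $e$.

**Corners.** A *corner* is an incident pair $c=(v,f)$ of a vertex and a face. In the finite case the root corner is $c_0=(v_0,f_0)$. Let $e(c)$ be the edge that follows $c$ counterclockwise around $v$. There are two ways to pass this edge:

- crossing it leads to the next corner $\alpha(c)$ at the vertex $v$;
- walking along it leads to the next corner $\beta(c)$ of the face $f$.

For each edge $e$ there are exactly two corners $c,\bar c$ with $e(c)=e(\bar c)=e$. They lie at different ends and on different sides of $e$, and

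$$\alpha(c)=\beta(\bar c),\qquad \beta(c)=\alpha(\bar c). \tag{2}$$

Let $H$ be the plane graph whose nodes are the corners and the vertices of $\Gamma$, with each corner $c=(v,f)$ joined to $\alpha(c)$, to $\beta(c)$ and to $v$. Its faces are:

- a triangle $v,c,\alpha(c)$ for each corner;
- a quadrilateral $c,\alpha(c),\bar c,\beta(c)$ for each edge of $\Gamma$;
- a polygon of $\beta$-edges for each face of $\Gamma$.

In the finite case, the roots of $H$ are $c_0$ and the polygon of $f_0$.

**The rules.** The first piece of data is a map $\eta$, subject to the following rule.

> **(R1)** $\eta$ is an exit system of $\Gamma$, and $(v,\eta(v))\in D$ for every non-root vertex $v$.

From $\eta$ and $D$ we compute one *arrow* at every non-root node of $H$.

A non-root vertex $v$ points to the corner $\varphi(v)$ that follows the edge $\eta(v)$ counterclockwise around $v$. The vertex $v_0$ points to $\varphi(v_0)=c_0$. A corner $c=(v,f)\ne c_0$, with $e=e(c)$, points to

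$$\begin{cases}\beta(c)&\text{if $e$ is not the exit of $f$},\\ \alpha(c)&\text{if $e$ is the exit of $f$ and }(v,e)\notin D,\\ v&\text{if $e$ is the exit of $f$ and }(v,e)\in D.\end{cases} \tag{3}$$

The second piece of data is a map $\kappa$ that chooses a side of every non-root face of $H$.

> **(R2)** The arrows and $\kappa$ together form an exit system of $H$.

Both rules are local. They are checked edge by edge, and the only faces of unbounded size are roots, which choose nothing.

**Proposition 2.** *(a) For a fixed $D$, two close pairs $(\eta,\kappa)$ and $(\eta',\kappa')$ satisfying (R1) and (R2) are equal.*

*(b) In the finite case, such a pair exists whenever every vertex can reach $v_0$ by allowed steps.*

*Proof of (a).* We define a height difference $\delta$ on corners. For $c=(v,f)$ and $e=e(c)$, prescribe

$$\begin{aligned}\delta(\alpha(c))-\delta(c)&=[\eta(v)=e]-[\eta'(v)=e],\\ \delta(\beta(c))-\delta(c)&=[\eta'(f)=e]-[\eta(f)=e].\end{aligned} \tag{4}$$

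A bracket is $1$ if the statement in it holds, and $0$ otherwise. It is $0$ for a root.

The increments sum to zero around every vertex and every face of $\Gamma$, since each has the same number of exits in the two systems. By (2), their sum around the quadrilateral of an edge $e$ is

$$\sum_u\big([\eta(u)=e]-[\eta'(u)=e]\big)=1-1=0,$$

where $u$ runs over the two ends and the two sides of $e$. These are all the faces of the plane graph of $\alpha$- and $\beta$-edges. So (4) defines $\delta$ up to an additive constant.

In the finite case we set $\delta(c_0)=0$. In the infinite case only finitely many increments are nonzero, and we choose the constant so that $\delta$ vanishes outside a finite set.

*Claim. Along the arrows computed from $\eta$, the value of $\delta$ does not decrease from one corner to the next.*

We check the three cases of (3).

1. The increment is $[\eta'(f)=e]\ge0$.
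2. Neither system may use $e$ as the exit of $v$, so the increment is $0$.
3. The next corner is $\varphi(v)$. Turning counterclockwise from $\varphi(v)$ to $c$, we do not cross $\eta(v)$. All the increments on the way are at most $0$, so $\delta(c)\le\delta(\varphi(v))$.

This proves the claim.

By (R2) and Lemma 2(a), the arrows have no cycle. From any corner they lead to $c_0$ in the finite case, and out of every finite set in the infinite case. Hence $\delta\le0$ everywhere.

Exchanging the two systems replaces $\delta$ by $-\delta$. So $\delta=0$, and (4) gives $\eta=\eta'$. The two pairs then have the same arrows, and $\kappa=\kappa'$ by Lemma 2(b). ∎

*Proof of (b).* Run a depth-first search from $v_0$ against the allowed directions, scanning the edges at each vertex counterclockwise. We describe it as a walk on corners, starting at $c_0$. At a corner $c=(v,f)$, with $e=e(c)=\{v,u\}$:

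- if $e=\eta(v)$, return to $u$ by moving to $\beta(c)$;
- if $u$ has not been visited and $(u,e)\in D$, set $\eta(u)=e$ and move to $\beta(c)$;
- otherwise move to $\alpha(c)$.

Stop on returning to $c_0$. By the hypothesis, the search reaches every vertex, and hence visits every corner. The edges $\eta(u)$ form a spanning tree. The first corner visited at a vertex $v$ is $\varphi(v)$.

The walk changes face only by an $\alpha$-move, and such a move crosses an edge outside the tree. For $f\neq f_0$, let $\eta(f)$ be the edge through which the walk first enters $f$. Two faces cannot receive the same edge, because each would then have been discovered before the other. By Euler's formula there are as many non-root faces as edges outside the tree. So (R1) holds.

*Claim. In the second and third cases of (3), the next corner lies in a face discovered strictly before $f$.*

Let $c=(v,f)$ with $e(c)=e=\eta(f)$, and write $\bar c=(u,f')$. The walk first entered $f$ by an $\alpha$-move from $\bar c$.

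In the second case the arrow leads into $f'$, which was discovered earlier.

In the third case $(v,e)\in D$. Nevertheless, the search at $\bar c$ did not walk along $e$ to $v$. So $v$ had already been visited. The corner $\varphi(v)$ was therefore visited before the walk first entered $f$. This proves the claim.

In the first case of (3) the face does not change. A cycle of arrows would thus consist of $\beta$-moves going all the way around one face. But these moves stop at the exit of the face, or at $c_0$ if the face is $f_0$. So the arrows have no cycle, and Lemma 2(c), applied to $H$, provides $\kappa$. ∎

### 3.4. One mark on each loop: proof of Theorem 4

A *decoration* of a colouring consists of a direction on every bichromatic edge, together with a pair $(\eta,\kappa)$. We impose one more rule.

> **(R0)** In each triangle that is not monochromatic, the two bichromatic sides both point away from the apex or both point towards it.

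So all the edges crossed by one curve point to the same side of that curve. Let $D$ allow monochromatic edges in both directions, and bichromatic edges only in their given direction. The decoration is *valid* if it satisfies (R0), (R1) and (R2).

A triangle is *marked* if its two bichromatic sides point away from its apex and its exit is its third side.

**Step 1: loops are crossed outwards.** Consider a loop in a valid decoration, and let $U$ be the finite set of vertices inside it. The root vertex is not in $U$. If the edges crossed by the loop pointed inwards, $U$ would be closed under exits. This contradicts Lemma 2(a).

**Step 2: property (c).** Let $E_U$ be the set of edges with an end in $U$, and $F_U$ the set of triangles with a vertex in $U$. The elements of $U$, $E_U$ and $F_U$ cut the inside of the loop into points, open arcs and open discs. Hence

$$|U|-|E_U|+|F_U|=1.$$

By Step 1, no vertex outside $U$ has its exit in $E_U$. So every edge of $E_U$ is the exit of an element of $U\cup F_U$. It follows that exactly one element of $U\cup F_U$ has its exit outside $E_U$.

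Such an element is a triangle with exactly one vertex in $U$, whose exit is the opposite side. This is the same as a marked triangle crossed by the loop. Its apex lies just inside the loop, as required.

**Step 3: uniqueness.** Take two close valid decorations of one colouring. Their directions agree along every loop, by Step 1. They agree somewhere on each bi-infinite curve, and hence all along it, by (R0). So they define the same set $D$, and Proposition 2(a) shows that they are equal. This proves (b) and the uniqueness in (d).

**Step 4: existence.** In a disc with white boundary, direct every bichromatic edge out of its loop. From any vertex we can move inside its component and then cross the outer boundary of that component. This lowers the number of loops that surround us. Repeating, we reach the component of the boundary, and then $v_0$. Proposition 2(b) now gives a valid decoration, which completes (d).

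For (a), restrict the colouring to larger and larger discs, recolour their boundaries white, and take a limit point of their decorations. The rules are local, so the limit is valid. ∎

### 3.5. Using the certificate to prove Theorems 1, 2 and 3(a)

We first record how to pass to infinite volume.

**Lemma 3.** *Fix an SFT, weights $w$ and a projection $\pi$. Let $\nu_j$ be probability measures on the locally admissible patterns on boxes $Q_j$ increasing to $\mathbb Z^d$. Assume that $\nu_j$ satisfies (1) for every box contained in $Q_j$, and that $\pi\nu_j$ converges to $\mu$ on cylinders. Then $\mu$ has a local representation with these data. It can be chosen translation invariant if $\mu$ is.*

*Proof.* Take a limit point $\nu$ of the $\nu_j$. It is carried by the SFT and projects to $\mu$. Equations (1) are linear in cylinder probabilities, so they pass to the limit. If $\mu$ is invariant, average the translates of $\nu$ over large boxes and take a limit point again. ∎

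*Proof of Theorem 1, (3)⇒(1).* Let $d=2$, and let $\Gamma$ be the barycentric subdivision of the square lattice. Colour the sites of $\mathbb Z^2$ black and the centres of the squares white. Colour the midpoint of an edge black exactly when the edge is open. The black components then correspond to the clusters.

The letter at a site records the colours and the decoration in one fundamental domain. These conventions and (R0)–(R2) define an SFT $X$. The projection keeps the states of the two edges stored at the site. It has no diamonds, by Theorem 4(b). Give a letter the weight

$$\lambda^{\#\{\text{its open edges}\}}\;q^{\#\{\text{its marked triangles with black apex}\}}.$$

Fix a box $\Lambda$ and a boundary condition $\xi$. Choose a larger box $\Lambda'$ so that any two sites of $\Lambda$ joined by open edges of $\xi$ not contained in $\Lambda$ are already joined by such edges within $\Lambda'$. Consider the edge configurations on $\Lambda'$ that equal $\xi$ on the edges not contained in $\Lambda$. For these, the number of clusters in $\Lambda'$ differs by a constant from the exponent of $q$ in $\phi^\xi_\Lambda$.

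Surround $\Lambda'$ by a white frame, to obtain a triangulated disc. By Theorem 4(d), each of these configurations has exactly one decoration. That decoration has exactly one marked triangle with black apex for each cluster. So the decorated configurations, weighted by the local factors $\lambda$ and $q$, give the edges of $\Lambda$ exactly the law $\phi_\Lambda^\xi$.

Now take a box well inside $\Lambda$, and two locally admissible patterns $P,P'$ on it with the same border. Replacing $P$ by $P'$ is a bijection from the decorated configurations containing $P$ to those containing $P'$. It multiplies the weight by $w(P')/w(P)$. So (1) holds.

Equations (1) are preserved by convex combinations over $\xi$. We choose the combination that gives the marginal of $\mu$, let $\Lambda$ increase to $\mathbb Z^2$, and apply Lemma 3.

For integer $q$ and any $d$, use the colours of Example 1 instead of decorations, with weight $\lambda$ for each open edge. A configuration on $\Lambda'$ with $k$ clusters has $q^k$ colourings, and the rest of the argument is unchanged. ∎

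*Proof of Theorem 2.* Let $\Gamma$ be the triangular lattice. Put the weight $x$ on every bichromatic edge and the weight $n$ on every marked triangle. Place a finite domain inside a disc with white boundary. By Theorem 4(d), the weighted decorated colourings project exactly to the loop model in that domain. Equations (1) hold well inside the domain, by the same bijection as above. Lemma 3 applies. ∎

**Remark.** The models constructed here have hard constraints. We prove that each of the given measures is the projection of *some* Gibbs measure. We do not claim that every Gibbs measure of $X$ projects to a random-cluster measure.

*Proof of Theorem 3(a).* Use the barycentric subdivision again. Colour a site black if it carries $1$, and the midpoint of an edge black if both its ends carry $1$. All other vertices are white. Put $a(v)=1$ for the black sites of $\mathbb Z^2$, and $a(v)=0$ for all other vertices.

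To the decoration we add two counters with values in $\mathbb Z/M\mathbb Z$. Each vertex $v$ holds a value $y(v)$, subject to

$$y(v)=a(v)+\sum_u y(u),$$

where $u$ runs over the neighbours of $v$ that have the same colour and whose exit leads to $v$.

Each bichromatic edge $e$ holds a value $z(e)$. Let $v$ be its tail. Put $b(e)=y(v)$ if $e$ is the exit of $v$, and $b(e)=0$ otherwise. Follow each curve with the tails on the left. When it enters a triangle through $e$ and leaves through $e'$, require

$$z(e')=\begin{cases}b(e')&\text{if the triangle is marked},\\ z(e)+b(e')&\text{otherwise.}\end{cases}$$

If the triangle is marked and its apex is black, also require $z(e)\in R$. These rules define an SFT $Z$.

*The image is contained in $Y_{M,R}$.* Let $C$ be a finite black component. Since exits have no cycle, they lead every vertex of $C$ out of $C$. By Step 1 of Section 3.4, they do so across its outer boundary. So the values $b(e)$ along this loop add up to the size of the island modulo $M$. The loop has exactly one mark, where this sum is tested.

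*The image is all of $Y_{M,R}$.* A configuration of $Y_{M,R}$ with finitely many $1$s has a lift. Take a decoration given by Theorem 4(a), set $y=0$ on white vertices, and compute the other counters from their equations.

Such configurations are dense in $Y_{M,R}$. Given a pattern of the shift on a square, surround it by a ring of $1$s. Attach to the ring a tail that makes the size of its island belong to $R$, and put $0$ elsewhere. The other islands are islands of the original configuration. Since the image of $Z$ is closed, it equals $Y_{M,R}$.

*There are no diamonds.* Two close lifts of one configuration have the same decoration, by Theorem 4(b). If they have different values of $y$ at $v$, they also do at a neighbour whose exit leads to $v$. Exits have no cycle, so this would give infinitely many differences. Hence the values of $y$ agree.

If they have different values of $z$ on an edge, they also do on the preceding edge of the curve, and the triangle between the two is unmarked. This is impossible on a loop, which has a mark. On a bi-infinite curve it would give infinitely many differences. ∎

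Finally, the finite case strengthens Reinhardt's theorem [19]. A picture language is *unambiguously recognizable* [1] if it is the projection of a language defined by $2\times2$ tiles and each of its pictures has exactly one preimage.

**Corollary 1.** *The language of rectangular binary pictures with exactly one island is unambiguously recognizable.*

*Proof.* Colour the subdivision as in the last proof, add a white frame, and place the root at a corner of the frame. Store the data of the frame in the nearest cells of the picture. By Theorem 4(d) there is exactly one decoration, and it has one mark with black apex for each island.

Count these marks along each row and then down the last column, with counters that stop at $2$. Require the total to be $1$. The counters are determined by the decoration, and all the rules have bounded range. Writing in each cell the contents of a bounded neighbourhood turns the rules into $2\times2$ tiles and preserves uniqueness. ∎

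## Conclusion

In the plane, every positive weight per cluster or per loop can be produced by finitely many states with positive local weights. From dimension three on, clusters can realize arbitrary permutations, and only the integer cluster weights remain local. Two features of the planar construction lead to questions that we leave open.

**Question 1.** Our rules forbid some local patterns. For non-integer $q$, can a planar random-cluster measure be a sliding block factor of a Gibbs measure for a finite-range interaction with no hard constraints?

**Question 2.** Our search always turns counterclockwise, so the rules are not invariant under reflections. For which $q$ is there a local representation that is invariant under all symmetries of the square lattice?
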